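\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand\pa{\partial}
\newcommand\cA{\mathcal A}
\newcommand\cN{\mathcal N}
\newcommand\bK{\mathbf K}
\newcommand\bL{\mathbf L}
\newcommand\bGW{\mathbf{GW}}
\newcommand\bq{\mathbf q}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\Perf{\mathrm{Perf}}
\newcommand\Met{\mathrm{Met}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Res{\mathrm{Res}}
\newcommand\can{\mathrm{can}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\title{A Darboux theorem for classical field theories \\ and the $L$-theory of differential operators}
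\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a system of partial differential equations, with or without gauge symmetries, which carries a $(-1)$-shifted symplectic structure is equivalent to a Batalin--Vilkovisky theory near each of its points, however singular. Near a compact family of formal solutions the only obstruction is a Maslov class in real topological $K$-theory, and it can be non-zero. Both statements come from a computation of the hermitian $K$-theory of rings of differential operators with arbitrary coefficients.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper compares two descriptions of a classical field theory. One uses a local action. The other uses the equations of motion together with a shifted symplectic structure.

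\subsection*{Motivation: which field theories come from an action?}

The classical Batalin--Vilkovisky (BV) construction takes an action with its gauge symmetries, and returns a differential graded object with a symplectic form of degree $-1$. For finitely many degrees of freedom, derived symplectic geometry \cite{PTVV} provides a dictionary that can be read both ways. Anel and Calaque \cite{AC} identify the output, for a group of symmetries, as the shifted symplectic reduction of a derived critical locus. Conversely, the Darboux theorems of \cite{BBJ,BG} say that a $(-1)$-shifted symplectic derived scheme is locally a derived critical locus, and \cite{BBBJ} gives local models for stacks.

The BV formalism was designed for field theories, where functions become local functionals and matrices become differential operators. The passage from actions to symplectic structures is available there \cite{BBH,Pa,KSY}. The way back is a form of the inverse problem of the calculus of variations. The closest earlier results are the following.
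\begin{itemize}
\item An ordinary differential equation in normal form that preserves a symplectic form is variational (Henneaux \cite{He}).
\item A conserved presymplectic current on a regular system of partial differential equations yields, locally, a lagrangian whose Euler--Lagrange equations are \emph{consequences} of the system \cite{BHL,Kh,Dr}. Khavkine \cite{Kh} asks for a non-degeneracy condition that would make them equivalent to it.
\item Grigoriev and his collaborators attach a BV system to a presymplectic gauge PDE, under regularity assumptions \cite{Gr,DGG}. Equivalence with the original equations is there an additional condition, called completeness \cite{DGM}.
\end{itemize}

The finite dimensional proofs use that a matrix which is invertible at a point is invertible nearby. This fails for operators: $1+u\pa$ is invertible on no neighbourhood of $u=0$. The difficulty is concentrated at the non-generic points, where orders drop and symbols degenerate.

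\begin{quote}
\textbf{We supply the missing half of the dictionary at every point, and we determine the obstruction to using it globally.}
\end{quote}

\subsection*{Main results}

A \emph{gauge system} consists of finitely many fields, ghosts, and generators of negative degree (equations and identities between them), with a local differential $Q$. Coefficients may be polynomial, analytic or smooth. We write $B$ for the ring of functions on the infinite prolongation of the equations, and call its prime ideals \emph{points}. A \emph{symplectic structure} is a closed, $Q$-invariant, local $2$-form of degree $-1$ which is non-degenerate on the equations and up to homotopy. In a \emph{BV model}, the generators of negative degree are the anti-fields and anti-ghosts, and the form is the standard one.

\begin{ThmA}[see Theorem \ref{thm-local}]\label{thm:A}
Near every one of its points, a symplectic gauge system is equivalent to a BV model. This model has the same ghosts, and its fields are the original ones together with finitely many auxiliary fields.
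\end{ThmA}

No regularity, formal integrability or genericity is assumed. For smooth or analytic coefficients, a BV model is locally given by an action solving the classical master equation. For algebraic coefficients this action may be multivalued (Lemma \ref{lem-master}). The proof also answers Khavkine's question, once auxiliary fields are allowed: Corollary \ref{cor-inverse} gives a necessary and sufficient condition for an arbitrary finite system of differential equations to be locally variational.

The second result says that nothing but topology prevents a single BV model from covering a large region.

\begin{ThmA}[see Theorem \ref{thm-global}]\label{thm:B}
Consider a real symplectic gauge system, and a compact polyhedron $\Sigma$ in its space of formal solutions. There is a natural Maslov class
\[
m(\omega)\in[\Sigma,U/O]=KO^1(\Sigma),
\]
and the system is equivalent to a BV model near $\Sigma$ if and only if $m(\omega)=0$.
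\end{ThmA}

For instance, one BV model suffices along any given solution over a closed ball of space-time. Theorem \ref{thm:B} is a field theoretic counterpart of the theorem of Giroux and Latour on generating functions \cite{Gi,La}. We exhibit a regular linear system of second order whose Maslov class is not zero.

Both theorems have the same source. As in the surgery argument of Bouaziz and Grojnowski \cite{BG}, the problem is governed by an odd $L$-group in the sense of Wall and Ranicki \cite{Wa,Ra1}. Here it is the group $L_3$ of the ring $B[\pa]$ of differential operators, and it turns out that the derivatives do not contribute.

\begin{ThmA}[see Theorem \ref{thm-L}]\label{thm:C}
Let $B$ be a commutative $\QQ$-algebra with commuting derivations $\pa_1,\dots,\pa_n$. If $K_0(B)$ has no non-zero divisible subgroup, then $L_3(B)\to L_3(B[\pa])$ is an isomorphism. In particular, $L_3(B[\pa])=0$ when $B$ is local.
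\end{ThmA}

This is a relative of Quillen's theorem on filtered rings \cite{Qu}, of Karoubi's homotopy invariance \cite{Ka1}, and of the theorems of Connes \cite{Co} and Cuntz \cite{Cu} on crossed products and the Weyl algebra. Quillen's method needs $B$ regular and noetherian, whereas our rings are usually neither. We use instead the fractional powers $\pa^s$ of pseudo-differential calculus. The square root $\pa^{1/2}$ is the one that is compatible with duality.

Let us state the limits of these results. Gauge symmetries are infinitesimal, closed forms have finitely many components (Remark \ref{rem-closed}), and space-time is parallelized by commuting vector fields. We do not claim that the auxiliary fields can be chosen compatibly with further rigid symmetries.

\subsection*{Description of the paper}

Section \ref{sec1} sets up gauge systems and their symplectic structures.

\medskip

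Section \ref{sec2} proves Theorem \ref{thm:C}. It can be read on its own.

\medskip

Section \ref{sec3} attaches a class in $L_3(B[\pa])$ to a symplectic gauge system, and builds a BV model when this class vanishes.

\medskip

Section \ref{sec4} proves Theorems \ref{thm:A} and \ref{thm:B}.

\medskip

Section \ref{sec5} treats the inverse problem, shifted moment maps, and a system with non-zero Maslov class.

\section{Derived symplectic geometry of field theories}\label{sec1}

\subsection{Differential functions and variational forms}

All rings contain $\QQ$. For a commutative ring $C$ with commuting derivations $\pa_1,\dots,\pa_n$, we write $C[\pa]$ for the ring of formal operators $\sum c_\mu\pa^\mu$. It has the involution $(c\,\pa^\mu)^*=(-\pa)^\mu c$. On matrices, $*$ includes transposition.

An \emph{algebra of differential functions} in the fields $u=(u^1,\dots,u^m)$ is such a ring $V$, with elements $u^a_\mu=\pa^\mu u^a$ and commuting derivations $\pa/\pa u^a_\mu$ dual to them (compare \cite{BDK}). We require that each element be killed by almost all the $\pa/\pa u^a_\mu$, and that $[\pa/\pa u^a_\mu,\pa_i]=\pa/\pa u^a_{\mu-1_i}$, which is zero if $\mu_i=0$. The polynomial, analytic or smooth functions of finite order on an open subset of a jet space are examples. The notion is stable under localization, and under adjoining new variables $w$ polynomially with all their derivatives. We denote the latter operation by $V\{w\}$.

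Let $x_0=u$. Let $x_j$ ($j\geq1$) be columns of variables of degree $j$, called \emph{ghosts}, and let $y_j$ ($j\geq0$) be columns of variables of degree $-1-j$. There are finitely many variables in total. We give \emph{weight} $j$ to $x_j$ and its derivatives, and weight $0$ to $V\{y\}$. Let $A$ be the graded-commutative algebra $V\{y,x_1,x_2,\dots\}$, completed in each degree with respect to the weight. Its part of weight zero is $A_0=V\{y\}$.

Let $\Omega^\bullet(A)$ be generated over $A$ by the $dv_\mu$, where $v$ runs over all the variables, and completed in the same way. The symbol $dv_\mu$ has the degree and the weight of $v$. The \emph{variational $p$-forms} are
\[
\cA^p(A)=\Omega^p(A)\Big/\sum_i\pa_i\Omega^p(A),
\]
and $\cA^{p,cl}(A)$ is the kernel of $d$. For two columns $p,q$ we write $\la p,q\ra$ for the class of $\sum p_aq_a$. Each variational $1$-form is uniquely of the shape $\la p,dv\ra$.

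A \emph{vector field} will mean an evolutionary one, $\sum\pa^\mu(q_v)\,\pa/\pa v_\mu$. Cartan's formula for the vector fields that count degree and weight gives:
\begin{equation}\label{eq-euler}
0\to\cA^0\to\cA^1\to\cA^2\to\cdots\quad\text{is exact in each non-zero degree and in each positive weight.}
\end{equation}

\subsection{Gauge systems}

\begin{Def}
A \emph{gauge system} is an algebra $A$ as above, with a vector field $Q$ of degree $1$ such that $Q^2=0$.
\end{Def}

For degree reasons, $Qx_j$ has weight at least $j+1$. Hence $Q$ is the sum of a differential $\delta$ of weight zero, which kills all the $x_j$, and of terms that raise the weight. The entries of $e=\delta y_0$ lie in $V$ and are the \emph{equations}. Let $I\subset V$ be the differential ideal they generate, and put
\[
B=V/I=H^0(A_0,\delta),\qquad R=B[\pa].
\]
Working \emph{on shell} means reducing coefficients along $A\to B$. On shell we have
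\[
d(Qx_j)=a_j\,dx_{j+1},\qquad d(Qy_0)=\ell\,dx_0,\qquad d(Qy_{j+1})=b_j\,dy_j,
\]
for matrices $a_j,\ell,b_j$ over $R$. These form the \emph{tangent complex}, a bounded complex of free right $R$-modules
\[
\cdots\to X_1\xrightarrow{a_0}X_0\xrightarrow{\ \ell\ }Y_0\xrightarrow{b_0}Y_1\to\cdots.
\]

A \emph{morphism} is a continuous homomorphism of graded algebras that commutes with $Q$ and the $\pa_i$ and satisfies the chain rule, so that it acts on forms. It is an \emph{equivalence} if it induces an isomorphism on $B$ and a quasi-isomorphism of tangent complexes.

\begin{Exa}
Adding \emph{auxiliary fields} means adjoining variables $w$ of degree $0$ and $y_w$ of degree $-1$, with $Qy_w=w$. This is an equivalence. Inverting $g\in V$ replaces $B$ with $B[1/g]$, and it is an equivalence when $g\in1+I$.
\end{Exa}

A property holds \emph{near} a point $\mathfrak p\in\operatorname{Spec}B$ if it holds after inverting a function that does not vanish at $\mathfrak p$.

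\subsection{Symplectic structures and BV models}

Let $\omega\in\cA^{2,cl}(A)$ have degree $-1$, and assume that its Lie derivative $Q\omega$ is zero. The \emph{body} of $\omega$ is obtained by setting the variables of non-zero degree to zero, while keeping their differentials. It is uniquely of the form
\[
\sum_{j\geq0}\epsilon_j\la\Phi_j\,dy_j,dx_j\ra,
\]
where the $\Phi_j$ are matrices over $V[\pa]$. Let $\phi_j$ be the image of $\Phi_j$ over $R$. On shell, $Q\omega=0$ says that $\phi_0\ell$ is self-adjoint and that $\phi_{j+1}b_j=\pm a_j^*\phi_j$. We fix the signs $\epsilon_j$ once and for all, with $\epsilon_0=1$, so that the following diagram commutes:
\begin{equation}\label{eq-duality}
\begin{tikzcd}
\cdots\ar[r]&X_1\ar[r,"a_0"]\ar[d,"\phi_1^*"]&X_0\ar[r,"\ell"]\ar[d,"\phi_0^*"]&Y_0\ar[r,"b_0"]\ar[d,"\phi_0"]&Y_1\ar[r]\ar[d,"\phi_1"]&\cdots\\
\cdots\ar[r]&Y_1^*\ar[r,"b_0^*"]&Y_0^*\ar[r,"\ell^*"]&X_0^*\ar[r,"a_0^*"]&X_1^*\ar[r]&\cdots
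\end{tikzcd}
\end{equation}

\begin{Def}
The form $\omega$ is \emph{symplectic} if \eqref{eq-duality} is a quasi-isomorphism. An equivalence $f:(A',\omega')\to(A,\omega)$ is \emph{symplectic} if $f\omega'-\omega=Q\kappa$ for some closed $2$-form $\kappa$. Two symplectic gauge systems are \emph{equivalent} if a chain of symplectic equivalences connects them.
\end{Def}

\begin{Rem}\label{rem-closed}
In \cite{PTVV}, a closed form is a cocycle $\omega_2+\omega_3+\cdots$ for $Q+d$. If the sum is finite, \eqref{eq-euler} allows us to remove its last term by a coboundary, until only $\omega_2$ is left. We do not consider infinite sums.
\end{Rem}

\begin{Def}
A \emph{BV model} is a symplectic gauge system in which $y_j$, then written $x_j^*$, has as many entries as $x_j$, and $\omega$ is $\omega_\can=\sum_j\epsilon_j\,d\la x_j^*,dx_j\ra$.
\end{Def}

\begin{Lem}\label{lem-master}
In a BV model, $\iota_Q\omega_\can=\alpha+dS_+$, where $\alpha=\pm\la e,du\ra$ is a closed $1$-form on $V$ and $S_+\in\cA^0(A)$ has positive weight. If $\alpha=dS_0$, then $S=S_0+S_+$ satisfies the master equation $\{S,S\}=0$.
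\end{Lem}
\begin{proof}
The form $\iota_Q\omega_\can$ is closed. Its part of weight zero is $\alpha$, and the rest is exact by \eqref{eq-euler}. The equation $Q^2=0$ gives $d\{S,S\}=0$. As $\{S,S\}$ has degree $1$, it vanishes by \eqref{eq-euler}.
\end{proof}

Without ghosts, a BV model is thus the derived zero locus $Z(\alpha)$ of a closed $1$-form, as in \cite{AC}. For smooth or analytic functions, $\alpha$ is exact on a neighbourhood of any jet, by the usual homotopy formula.

\section{The $L$-theory of differential operators}\label{sec2}

\subsection{Lagrangians and the group $L_3$}

Let $R$ be a commutative ring $B$, or a ring $B[\pa]$. Free $R$-modules have a well-defined rank if $B\neq0$. Indeed, a minimal prime of $B$ is a differential ideal, so $R$ maps to a non-zero noetherian ring.

For $Y=R^r$, we equip $H(Y)=Y\oplus Y^*$ with the skew-hermitian form $\eta^*y'-y^*\eta'$. The union of the automorphism groups of these forms is $\Sp(R)$. A \emph{lagrangian} is a stably free direct summand $\Lambda\subset H(Y)$ with $\Lambda=\Lambda^\perp$. The lagrangian complements of $Y^*$ are the graphs of self-adjoint matrices $Y\to Y^*$.

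We write $L_3(R)$ for Wall's group $L_3^h(R)$. We need three facts about it \cite[Ch.~6]{Wa}, \cite{Ra1}, \cite[Ch.~12]{Ra2}.
\begin{enumerate}
\item[(L1)] $L_3(R)$ is the cokernel of the hyperbolic map $K_1(R)\to\Sp(R)^{ab}$. A lagrangian $\Lambda$ has a class $[\Lambda]\in L_3(R)$, that of the formation $(H(Y);Y^*,\Lambda)$, and $[gY^*]=[g]$.
\item[(L2)] $[\Lambda]=0$ if and only if, for some $k$, the lagrangian $\Lambda\oplus R^k\subset H(Y\oplus R^k)$ is complementary to the graph of a self-adjoint matrix.
\item[(L3)] A quasi-isomorphism as in \eqref{eq-duality} is an algebraic Poincar\'e complex. Its class in $L_3(R)$ is a homotopy invariant. It is represented by the image of $X_0\oplus Y_1^*\to Y_0\oplus Y_0^*$ in the total complex (the instant surgery obstruction).
\end{enumerate}
By (L1), $L_3$ commutes with filtered colimits. Block unipotent symplectic matrices are commutators, so a symplectic matrix with invertible upper left block has class zero. Over a commutative local ring such matrices generate $\Sp$, and $L_3$ vanishes.

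\subsection{Adjoining one derivation}

In this subsection $C$ is an associative ring with a derivation $c\mapsto c'$, and $C[\pa]$ is defined by $\pa c-c\pa=c'$. When $C$ has an involution, we assume that it commutes with the derivation and we set $\pa^*=-\pa$.

Let $\bK$ be non-connective $K$-theory. It is a localizing invariant. Since our rings contain $\QQ$, the map $\bK(C)/p\to\bK(C[s])/p$ is an equivalence for every prime $p$ \cite{We}.

If $C$ has an involution, $\Perf(C)$ is a Poincar\'e $\infty$-category \cite{CDH1} for the spectrum of skew-hermitian forms $\bq_C(M)=\hom_{C\otimes C}(M\otimes M,C)^{hC_2}$. By the main theorem of \cite{CDH4} (see also \cite{Sch}), there is a natural fibre sequence
\begin{equation}\label{eq-fundamental}
\bK_{hC_2}\longrightarrow\bGW\longrightarrow\bL .
\end{equation}
Here $\pi_1\bGW(C)=\Sp(C)^{ab}$, the first map is induced by the hyperbolic one, and $\bL$ is Ranicki's $L^{\la-\infty\ra}$. The functor $\bL$ vanishes on metabolic categories, and sends sequences that are exact up to idempotent completion to fibre sequences. Moreover $\bL(C)\simeq\bL(C[s])$ when $s^*=s$. Indeed, the homotopy groups of $\bL(C)$ are filtered colimits of natural summands of Witt groups of Laurent polynomial rings over $C$, and Witt groups are homotopy invariant when $2$ is invertible \cite{Ka1,Ka2}.

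\begin{Prop}\label{prop-ore}
The inclusion $i_C:C\to C[\pa]$ induces an equivalence on $\bK/p$ for every prime $p$. If $C$ has an involution, it also induces an equivalence on $\bL$.
\end{Prop}

We first show that a natural left inverse is automatically a right inverse, in the spirit of Atiyah's rotation trick.

\begin{Lem}\label{lem-rotation}
Let $E$ be a homotopy invariant functor from rings, or from rings with involution, to abelian groups. Assume that there are maps $r_C:E(C[\pa])\to E(C)$ with $r_C\,i_C=1$, natural for homomorphisms that respect derivations. Then $i_C\,r_C=1$.
\end{Lem}
\begin{proof}
Give $D=C[\pa]$ the derivation $[\pa,-]$, and call $\tilde\pa$ the new generator of $D[\tilde\pa]$. The element $t=\tilde\pa-\pa$ is central, so $D[\tilde\pa]=D[t]$. The map $i_C$ respects derivations. It induces $j:D\to D[t]$ with $j(c)=c$ and $j(\pa)=\pa+t$.

Both $j$ and $i_D$ are sections of the evaluation at $t=0$. This evaluation is an isomorphism on $E$, by the homotopy $t\mapsto st$. Hence $j=i_D$ on $E$, and $i_C\,r_C=r_D\,j=r_D\,i_D=1$.
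\end{proof}

The retractions will be taken ``at $\pa=\infty$''. Let $\Psi$ be the ring of pseudo-differential operators $\sum_{k\gg-\infty}c_kz^k$, where $z=\pa^{-1}$. Let $\Psi_0$ be the subring defined by $k\geq0$, and let $\sigma:\Psi_0\to C$ be the reduction modulo $z$. The derivation extends to $\Psi$ with $z'=0$. For $s\in\QQ$, put
\[
\theta_s(P)=\sum_{k\geq0}\binom{-s}{k}P^{(k)}z^k .
\]
If $s$ is an integer, this is $z^sPz^{-s}$. Each coefficient is a polynomial in $s$, so identities valid for integers are valid for all $s$. Thus the $\theta_s$ are automorphisms of $\Psi$ and of $\Psi_0$, and
\[
\theta_s\theta_{s'}=\theta_{s+s'},\qquad\sigma\theta_s=\sigma,\qquad\theta_s(P)^*=\theta_{-s}(P^*).
\]
Over $C[s]$ we may also take $s$ to be the variable.

\begin{Lem}\label{lem-trace}
Let $\Res(P)$ be the coefficient of $z$ in $P$. Put $\theta=\theta_{1/2}$ and $\tau(P)=\Res(\theta(P)z)$. Then $\tau:\Psi\to C$ extends $\sigma$, and for $c,c_1\in C$ we have
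\[
\tau(P^*)=\tau(P)^*,\qquad\tau\big(\theta(c)^*P\,\theta(c_1)\big)=c^*\tau(P)\,c_1 .
\]
\end{Lem}
\begin{proof}
That $\tau$ extends $\sigma$ is clear. The coefficient of $z$ in $z^kc$ is zero for $k\neq1$, because $\binom{-k}{1-k}=0$ for $k\leq0$. Hence $\Res$ is a map of $C$-bimodules, and $\Res(P^*)=-\Res(P)^*$. It follows that
\[
\tau(P^*)=\Res\big(\theta_{-1/2}(P)^*z\big)=\Res\big(z\,\theta_{-1/2}(P)\big)^*=\tau(P)^*
\]
and $\tau(P\theta(c))=\Res(\theta(P)\theta_1(c)z)=\Res(\theta(P)zc)=\tau(P)c$. Linearity on the left follows from these two identities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ore}]
The ring $\Psi$ is the Ore localization of $\Psi_0$ at the normal non-zero-divisor $z$. Let $\cN\subset\Perf(\Psi_0)$ be the thick subcategory generated by $N=\Psi_0/z\Psi_0$. The sequence
\[
\cN\to\Perf(\Psi_0)\to\Perf(\Psi)
\]
is exact up to idempotent completion \cite{NR}. The same holds for Poincar\'e categories when $C$ has an involution \cite[\S1.4]{CDH2}.

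Let $\rho:\Perf(\Psi_0)\to\Perf(C)$ be the extension of scalars along $\sigma$. We will give a natural null-homotopy of the map induced by $\rho|_{\cN}$ on $E=\bK/p$ and on $E=\bL$. Then $E(\rho)$ extends naturally to $E(\Psi)$. The composite
\[
E(C[\pa])\to E(\Psi)\to E(C)
\]
is left inverse to $i_C$, because $C\to\Psi_0\to C$ is the identity. So Lemma \ref{lem-rotation} applies to the homotopy groups of $E$.

Let $\Gamma_s$ be the restriction of scalars along $\theta_s:C\to\Psi_0$. As $\Gamma_sN=C$, it sends $\cN$ to $\Perf(C)$. On $\cN$ it commutes with base change in $C$, as one checks on $N$. This will ensure naturality.

\medskip
\emph{The case of $\bK/p$.} The exact sequence of $(\Psi_0,C)$-bimodules $0\to\Psi_0z\to\Psi_0\to C\to0$ gives a cofibre sequence $\Gamma_1\to\Gamma_0\to\rho$ of functors on $\cN$. By additivity, $\rho$ induces $\Gamma_0-\Gamma_1$. Now extend scalars to the ring $\Psi_0$ of $C[s]$, and restrict along $\theta_s$ with $s$ the variable. This is a functor $\cN\to\Perf(C[s])$ that specializes to $\Gamma_0$ at $s=0$ and to $\Gamma_1$ at $s=1$. Homotopy invariance gives the null-homotopy.

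\medskip
\emph{The case of $\bL$.} The metabolic category $\Met(C)$ consists of the arrows $F\to G$ in $\Perf(C)$, with forms given by the fibre of $\bq_C(G)\to\bq_C(F)$. The dual of $F\to G$ is $(G/F)^\vee\to G^\vee$. Since $\bL(\Met(C))=0$, it is enough to lift $\rho|_\cN$ naturally to a Poincar\'e functor $\cN\to\Met(C)$.

Write $\Gamma=\Gamma_{1/2}$, and send $M$ to the arrow $\Gamma M\to\rho M$ given by $m\mapsto m\otimes1$. The composite $\bq_{\Psi_0}(M)\to\bq_C(\rho M)\to\bq_C(\Gamma M)$ restricts scalars along $\theta$ and composes a form with $\sigma$. By Lemma \ref{lem-trace}, $\sigma$ extends to a map $\tau:\Psi\to C$ of $C$-bimodules with involution. The composite therefore factors through
\[
\hom_{\Psi_0\otimes\Psi_0}(M\otimes M,\Psi)^{hC_2}=\bq_\Psi(M\otimes_{\Psi_0}\Psi),
\]
which is zero for $M\in\cN$. This makes our lift a hermitian functor.

It remains to see that the induced map $\Gamma(M^\vee)\to(\rho M/\Gamma M)^\vee$ is an equivalence. Both sides are exact in $M$, so we may take $M=N$. Then $\rho N\simeq C\oplus C[1]$, with $\Gamma N$ as the first summand, and $N^\vee\simeq N[-1]$. Both sides are concentrated in degree $1$. They map compatibly to $\rho(N^\vee)\simeq(\rho N)^\vee$, and each of these two maps is an isomorphism on $H^1$. The claim follows.
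\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{Thm}\label{thm-L}
Let $B$ be a commutative ring with $n$ commuting derivations, and let $R=B[\pa]$. If $K_0(B)$ has no non-zero divisible subgroup, then $L_3(B)\to L_3(R)$ is an isomorphism.
\end{Thm}
\begin{proof}
Apply Proposition \ref{prop-ore} to $B\subset B[\pa_1]\subset B[\pa_1,\pa_2]\subset\cdots\subset R$. We get $\bL(B)\simeq\bL(R)$, and we get that the homotopy groups $G_i$ of the cofibre of $\bK(B)\to\bK(R)$ are $\QQ$-vector spaces. By \eqref{eq-fundamental}, the cofibre of $\bGW(B)\to\bGW(R)$ has as homotopy groups the coinvariants $\overline G_i$ of the duality acting on $G_i$.

The map $G_1\to K_0(B)$ has divisible image, so it is zero. We obtain a diagram with exact rows, in which the vertical maps are hyperbolic maps and the outer two are surjective:
\[
\begin{tikzcd}
G_2\ar[r]\ar[d,two heads]&K_1(B)\ar[r]\ar[d]&K_1(R)\ar[r]\ar[d]&G_1\ar[r]\ar[d,two heads]&0\\
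\overline G_2\ar[r]&\Sp(B)^{ab}\ar[r]&\Sp(R)^{ab}\ar[r]&\overline G_1 .
\end{tikzcd}
\]
As $K_1(R)\to\overline G_1$ is onto, $\Sp(R)^{ab}$ is generated by $\Sp(B)^{ab}$ and hyperbolic elements. This is surjectivity.

Now let $g\in\Sp(B)^{ab}$ become the hyperbolic image of $k\in K_1(R)$. The class of $k$ in $G_1$ dies in $\overline G_1$, so it is the class of $k_1-k_1^\vee$ for some $k_1\in K_1(R)$. The hyperbolic map kills $k_1-k_1^\vee$. We may therefore assume that $k$ comes from $K_1(B)$, and then, after changing $g$ by a hyperbolic element, that $k=0$. In that case $g$ comes from $\overline G_2$, hence from $K_1(B)$. This is injectivity.
\end{proof}

\section{From lagrangian complements to actions}\label{sec3}

\subsection{A differential Nakayama lemma}

The following lemma replaces the openness of invertibility. It is close in spirit to the lemmas of Levi and Ritt on isolated solutions \cite{Ri}.

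\begin{Lem}\label{lem-nakayama}
In a commutative ring with commuting derivations, let $J$ be the differential ideal generated by a finite family $e$. If $J=J^2$, then $gJ=0$ for some $g\in1+J$.
\end{Lem}
\begin{proof}
Let $J_k$ be the ordinary ideal generated by the $\pa^\mu e$ with $|\mu|\leq k$. Choose $N$ such that $e$ lies in $\sum_{i+j\leq N}J_iJ_j$. The Leibniz rule gives $J_k\subset\sum_{i+j\leq k+N}J_iJ_j$. Using this $s-1$ times, each time on one factor, we get
\[
J_k\subset\sum_{i_1+\dots+i_s\leq k+(s-1)N}J_{i_1}\cdots J_{i_s}.
\]
If $s>k+1$, every term has at least two indices that are at most $N$. Hence $J=J_N=J_N^2$. The ideal $J_N$ is finitely generated, so the usual Nakayama lemma applies.
\end{proof}

\subsection{Multipliers}

Let $e$ be any column of $r$ elements of $V$. Define $I$, $B$, $R$ and the linearization $\ell:X=R^m\to Y=R^r$ as before.

\begin{Def}\label{def-multiplier}
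A \emph{multiplier} is a matrix $\Phi$ over $V[\pa]$ such that $\la\Phi e,du\ra$ is closed. For a matrix $b$ over $V[\pa]$ with $be=0$, put
\[
\Lambda(\Phi,b)=\{(\ell\xi,\ \Phi^*\xi+b^*\zeta)\}\subset H(Y),
\]
where $\xi$ and $\zeta$ are arbitrary columns over $R$. The multiplier is \emph{non-degenerate} if $\Lambda(\Phi,b)$ is a lagrangian for some $b$.
\end{Def}

The orthogonal of $\Lambda(\Phi,b)$ is the kernel of $\pi(y,\eta)=(by,\ \Phi y-\ell^*\eta)$. On shell, $\Phi\ell$ is self-adjoint and $b\ell=0$, so $\Lambda(\Phi,b)$ is always isotropic.

\begin{Prop}\label{prop-EL}
Assume that $\Lambda=\Lambda(\Phi,b)$ is a lagrangian and that $[\Lambda]=0$. After adding auxiliary fields, there is a self-adjoint matrix $h$ over $V[\pa]$ such that $\{(y,-hy)\}$ is complementary to $\Lambda$. If $\Phi'$ agrees on shell with $\Phi+\ell^*h$, then $\Phi'e$ generates the differential ideal $I$ after inverting an element of $1+I$.
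\end{Prop}
\begin{proof}
Add $k$ fields $w$, replace $e$ with $(e,w)$, and extend $\Phi$ and $b$ by zero. This replaces $\Lambda$ with $\Lambda\oplus R^k$. So (L2) provides $h$ over $R$, which we lift and symmetrize.

Up to the self-duality of $H(Y)$ and a sign, $\pi$ is adjoint to a map onto the direct summand $\Lambda$. It therefore induces a split injection on $H(Y)/\Lambda^\perp=H(Y)/\Lambda$. Restricting it to the graph of $-h$, we find matrices $s,t$ over $V[\pa]$ such that $1-sb-t\Phi'$ has coefficients in $I$. Applying this operator to $e$ gives $e\equiv t\Phi'e$ modulo $I^2$.

Let $I'$ be the differential ideal generated by $\Phi'e$. We have shown that $I/I'$ is idempotent in $V/I'$, and Lemma \ref{lem-nakayama} concludes.
\end{proof}

\begin{Rem}
The localization is needed. For $n=1$ and $e=u$, the action $\int\frac12u^2+uu'^2$ has the Euler--Lagrange expression $u-u'^2-2uu''$, whose multiplier is $1$ on shell. This expression also vanishes on $u(t)=t^2/8$.
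\end{Rem}

\subsection{Construction of the BV model}

Let $(A,Q,\omega)$ be a symplectic gauge system. By \eqref{eq-euler}, the part of $\omega$ of weight zero is $d(\la p,du\ra+\la q,dy_0\ra)$. Subtracting $d\la q,y_0\ra$ from this primitive, we see that it equals $d\la\Phi_0y_0,du\ra$. As it is killed by $\delta$, the matrix $\Phi_0$ is a multiplier. Also $\delta y_1=by_0$, for a lift $b$ of $b_0$ with $be=0$.

The total complex of \eqref{eq-duality} is split exact. In it, $\Lambda(\Phi_0,b)$ is the image of the differential that arrives at $H(Y_0)$, and $\pi$ is the next differential. Hence $\Lambda(\Phi_0,b)$ is a lagrangian. We write $o(\omega)\in L_3(R)$ for its class.

\begin{Thm}\label{thm-BV}
The system is equivalent to a BV model if and only if $o(\omega)=0$. In that case there are symplectic equivalences $A\to\tilde A\leftarrow A'$ of the following kind. The system $\tilde A$ is obtained by adding auxiliary fields and inverting a function equal to $1$ on shell. The system $A'$ is a BV model with the same fields and ghosts as $\tilde A$.
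\end{Thm}

\begin{proof}
By (L3), $o(\omega)$ is invariant under symplectic equivalences. In a BV model $\phi_0=1$, so $\Lambda$ maps onto $Y_0^*$. An isotropic submodule with this property is a graph over $Y_0^*$. It is then complementary to $Y_0$, and its class is zero by (L2).

Assume now that $o(\omega)=0$. Steps 3 and 4 below are homological perturbation arguments of the kind used in \cite{BBH,FK}.

\medskip
\emph{Step 1: the equations.} Add the auxiliary fields of Proposition \ref{prop-EL}, and add $\pm\frac12Qd\la hy_0,dy_0\ra$ to $\omega$. For the right sign, this replaces $\phi_0$ with $\phi_0+\ell^*h$ and does not change the other $\phi_j$. After inverting an element of $1+I$, we may assume that $\Phi_0e$ generates $I$ and that $Y_0$ is complementary to $\Lambda$. We keep the name $A$ for the resulting system $\tilde A$.

Now $\pi$ maps $Y_0$ isomorphically onto the cocycles of the next term of the total complex. This says that
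\begin{equation}\label{eq-half}
(\phi_j):(Y_0\to Y_1\to\cdots)\longrightarrow(X_0^*\to X_1^*\to\cdots)\quad\text{is a quasi-isomorphism.}
\end{equation}

\medskip
\emph{Step 2: anti-fields and anti-ghosts.} We construct a differential $\delta$ on $A_0'=V\{x_0^*,x_1^*,\dots\}$ and a quasi-isomorphism $f_0:A_0'\to A_0$ of $V$-algebras, both commuting with the $\pa_i$. We begin with
\[
\delta x_0^*=\Phi_0e,\qquad f_0x_0^*=\Phi_0y_0,
\]
and we require, on shell, that $d(\delta x_{j+1}^*)=a_j^*\,dx_j^*$ and $d(f_0x_j^*)=\phi_j\,dy_j$.

We use the Hurewicz theorem for cotangent complexes \cite[\S7.4.3]{Lu}. Let $P\to A_0$ be a map of non-positively graded cdgas which is an isomorphism on $H^0$. Assume that $\mathbb L_{A_0/P}\otimes_{A_0}B$ has cohomology in degrees $\leq-k$, with $k\geq2$. Then so does the cone of the map, and $d$ identifies the two groups $H^{-k}$.

Assume that $P=V\{x_0^*,\dots,x_j^*\}\to A_0$ has been built. It is an isomorphism on $H^0$ by Step 1. Both algebras are semi-free over $V$, so $\mathbb L_{A_0/P}\otimes B$ is the cone of
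\[
\bigoplus_{i\leq j}R\,dx_i^*\longrightarrow\bigoplus_iR\,dy_i .
\]
By the dual of \eqref{eq-half}, its cohomology lies in degrees $\leq-2-j$. The entries of $(a_j^*dx_j^*,\ \phi_{j+1}dy_{j+1})$ are cocycles of degree $-2-j$ in this cone. They lift to pairs $(q,p)$ with $q\in P$, $p\in A_0$, $\delta q=0$ and $\delta p=f_0q$.

On shell, $(dq,dp)$ differs from the prescribed cocycle by a coboundary. This coboundary comes from $R\,dy_{j+2}$, so we can remove it by adding a coboundary to $p$. We then set $\delta x_{j+1}^*=q$ and $f_0x_{j+1}^*=p$. After finitely many steps the relative cotangent complex is acyclic, and $f_0$ is a quasi-isomorphism.

\medskip
\emph{Step 3: the differential.} Let $A'$ be the completion of $A_0'\{x_1,x_2,\dots\}$. Extend $\delta$ by zero and $f_0$ by the identity on the ghosts. We add terms of positive weight to them, so as to obtain $Q'$ and $f:A'\to A$ with $Q'^2=0$ and $fQ'=Qf$. Both are determined by their values on the variables, $f$ being given on $V$ by Taylor's formula.

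For $p>0$, let $D'_p$ be the complex of vector fields of weight $p$ on $A'$. Let $D_p$ be the complex of vector fields of weight $p$ along $f_0$. The differential of each is the commutator with $\delta$. The map $f_0:D'_p\to D_p$ is a quasi-isomorphism. To see this, filter both sides by the degree of the variable on which a field is evaluated. The filtration is finite, and on its quotients the map is a sum of shifted copies of $f_0:A_0'\to A_0$.

Suppose that $Q'^2$ and $fQ'-Qf$ raise the weight by at least $p$, with components $\beta\in D'_p$ and $\gamma\in D_p$ of weight $p$. The identities
\[
[Q',Q'^2]=0,\qquad(fQ'-Qf)Q'+Q(fQ'-Qf)=fQ'^2
\]
give $[\delta,\beta]=0$ and $[\delta,\gamma]=f_0\beta$. So $(\beta,\gamma)$ is a cocycle in the acyclic cone of $D'_p\to D_p$. Adding $\xi\in D'_p$ to $Q'$ and $\zeta\in D_p$ to $f$ changes it by $([\delta,\xi],\ f_0\xi-[\delta,\zeta])$, which is the general coboundary. We can therefore make it zero.

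The process converges, and $f$ is an equivalence. The terms we have added to $f$ are at least quadratic in the variables of non-zero degree, so they do not change its linear part.

\medskip
\emph{Step 4: the form.} Let $F$ denote the part of positive weight. We claim that $f:F\cA^{2,cl}(A')\to F\cA^{2,cl}(A)$ is a quasi-isomorphism, and that the same holds for on-shell variational $2$-forms of positive weight.

By completeness, we may fix a weight $p>0$ and use the differential $\delta$. By \eqref{eq-euler}, we may replace $\cA^{2,cl}$ with $\cA^0$ and $\cA^1$. Each complex under consideration is then a sum of terms $(M\otimes W)/\sum\pa_i(M\otimes W)$. Here $M$ is one of $A_0$, $\Omega^1(A_0)$, $B$ and $\Omega^1(A_0)\otimes B$, and $W$ is a space of polynomials of weight $p$ in the ghosts and their differentials. By Step 2, $f_0$ is a quasi-isomorphism on each $M$. The space $W$ is a summand of a sum of non-empty tensor products of free $\QQ[\pa]$-modules, hence is projective. The above quotient is thus an exact functor of $M$, and the claim follows.

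The parts of weight zero of $Q'\omega_\can$ and of $f\omega_\can-\omega$ vanish, by the choice of $\delta x_0^*$ and $f_0x_0^*$. These two forms make up a cocycle in the cone of $f$ on $F\cA^{2,cl}$. We thus find a closed form $\omega'$ with
\[
\omega'-\omega_\can\in F,\qquad Q'\omega'=0,\qquad f\omega'-\omega\in Q(F\cA^{2,cl}).
\]
Its body has $\Phi_0'=1$. Two corrections in $Q'(F\cA^{2,cl})$ will give $\Phi_j'=1$ for all $j$.

First, on shell, $\omega_\can$ is a cocycle and $f\omega_\can=\omega$. By the claim, $\omega'-\omega_\can$ is on shell the coboundary of a form $\sum_{j\geq1}\la h_j\,dx_{j+1}^*,dx_j\ra$. Lift the $h_j$ to $V[\pa]$, and subtract $Q'd\sum\la h_jx_{j+1}^*,dx_j\ra$ from $\omega'$. Now $\Phi_j'-1$ has coefficients in $I$.

Second, for $j\geq1$ write $\Phi_j'-1=\delta N_j$, where $N_j$ is an operator whose coefficients have degree $-1$ in $A_0'$. The body of $Q'd\la N_jx_j^*,dx_j\ra$ is $\pm\la(\delta N_j)dx_j^*,dx_j\ra$. Subtracting these forms with suitable signs, we obtain that $\omega'$ and $\omega_\can$ have the same body.

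\medskip
\emph{Step 5: Darboux coordinates.} Write $\omega'=d\lambda$, and expand $\lambda$ according to the number $k\geq1$ of factors $x^*$ or $dx^*$. Up to an exact form, the term with $k=1$ is $\sum\epsilon_j\la M_{ji}x_i^*,dx_j\ra$. The coefficients of the operator $M_{ji}$ have degree $i-j$ and involve only fields and ghosts. So $M_{ji}=0$ for $i<j$, and $M_{jj}=\Phi_j'=1$. The matrix $M$ is invertible, and we take $Mx^*$ as new variables $x^*$.

Now $\omega'=\omega_\can+d\lambda_k+\cdots$ with $k\geq2$. There is a unique vector field $\xi$ of degree $0$ with $\iota_\xi\omega_\can=\lambda_k$, and it raises the number of factors by $k-1$. In a fixed degree, the weight of a monomial tends to infinity with this number. Hence $\exp(-\xi)$ converges, and it removes $d\lambda_k$ up to terms with more factors. For the same reason, the successive substitutions converge to an automorphism of $A'$ that takes $\omega'$ to $\omega_\can$. Transporting $Q'$ and $f$ along it gives the BV model.
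\end{proof}

\section{The Darboux theorems}\label{sec4}

\subsection{Proof of Theorem \ref{thm:A}}

\begin{Thm}\label{thm-local}
Let $(A,Q,\omega)$ be a symplectic gauge system, and let $\mathfrak p$ be any prime ideal of $B$. Near $\mathfrak p$, the system is equivalent to a BV model, in the way described in Theorem \ref{thm-BV}.
\end{Thm}
\begin{proof}
The derivations extend to the local ring $B_{\mathfrak p}$, and $K_0(B_{\mathfrak p})=\mathbb Z$. By Theorem \ref{thm-L},
\[
\varinjlim_{g\notin\mathfrak p}L_3\big(B[1/g][\pa]\big)=L_3(B_{\mathfrak p}[\pa])\simeq L_3(B_{\mathfrak p})=0 .
\]
So $o(\omega)$ vanishes after inverting some $g\notin\mathfrak p$, and Theorem \ref{thm-BV} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Assume that $V$ is an $\RR$-algebra. A \emph{formal solution} is a homomorphism of $\RR$-algebras $B\to\RR$. We give the set of formal solutions the topology of pointwise convergence. Let $\Sigma$ be a subspace homeomorphic to a compact polyhedron. Let $B_\Sigma$ be obtained from $B$ by inverting the functions that vanish nowhere on $\Sigma$. A property holds \emph{near $\Sigma$} if it holds after inverting one of them.

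\begin{Lem}\label{lem-top}
The group $K_0(B_\Sigma)$ is finitely generated, and evaluation defines an injection $L_3(B_\Sigma)\to[\Sigma,U/O]$.
\end{Lem}
\begin{proof}
The image of $B_\Sigma$ in $C(\Sigma,\RR)$ is dense, by the Stone--Weierstrass theorem. A square matrix over $B_\Sigma$ is invertible as soon as it is invertible at each point of $\Sigma$.

If two projective modules give isomorphic vector bundles, approximate an isomorphism and its inverse by maps of modules. The two composites are invertible, so the modules are isomorphic. Hence $K_0(B_\Sigma)$ injects into the finitely generated group $KO^0(\Sigma)$.

As $\Sp(\RR)\simeq U$ and $\mathrm{GL}(\RR)\simeq O$, evaluation maps $L_3(B_\Sigma)$ to the cokernel of $[\Sigma,O]\to[\Sigma,U]$, which is a subgroup of $[\Sigma,U/O]$. Let $g\in\Sp(B_\Sigma)$ have trivial image. Over $C(\Sigma,\RR)$, it is stably the product of a hyperbolic matrix and of a null-homotopic one. The latter is a product of matrices close to $1$. So $g$ is a product of hyperbolic and block unipotent matrices over $C(\Sigma,\RR)$.

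Approximate each factor by a factor of the same type over $B_\Sigma$, and call the product $g_1$. Then $[g_1]=0$, and $g_1^{-1}g$ has an invertible upper left block. Thus $[g]=0$.
\end{proof}

The \emph{Maslov class} $m(\omega)$ is the image of $o(\omega)$ under
\[
L_3(B[\pa])\longrightarrow L_3(B_\Sigma[\pa])\xleftarrow{\ \sim\ }L_3(B_\Sigma)\hookrightarrow[\Sigma,U/O].
\]
The middle map is an isomorphism by Theorem \ref{thm-L} and Lemma \ref{lem-top}.

\begin{Thm}\label{thm-global}
A symplectic gauge system is equivalent to a BV model near $\Sigma$ if and only if $m(\omega)=0$.
\end{Thm}
\begin{proof}
The class $m(\omega)$ is zero if and only if $o(\omega)$ vanishes in $L_3(B_\Sigma[\pa])$. This happens if and only if $o(\omega)$ vanishes near $\Sigma$. We conclude with Theorem \ref{thm-BV}.
\end{proof}

\begin{Rem}
For smooth functions, a closed variational $1$-form is exact when its class in the real cohomology of degree $n+1$ of its domain is zero \cite{Ta}. If $\Sigma$ is contractible, Lemma \ref{lem-master} therefore gives a single solution of the master equation on a neighbourhood of $\Sigma$.
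\end{Rem}

\section{Examples}\label{sec5}

\subsection{The inverse problem of the calculus of variations}

Let $e$ be any finite system of differential equations. We say that $e$ is \emph{variational near $\mathfrak p$} if there are auxiliary fields $w$ and a closed form $\la\varepsilon,d(u,w)\ra$, defined near $\mathfrak p$, such that $\varepsilon$ and $(e,w)$ generate the same differential ideal. For smooth or analytic functions, $\varepsilon$ is then locally the Euler--Lagrange expression of an action. The next statement involves no ghosts and no resolution of the equations.

\begin{Cor}\label{cor-inverse}
The system $e$ is variational near $\mathfrak p$ if and only if it has a non-degenerate multiplier near $\mathfrak p$.
\end{Cor}
\begin{proof}
Let $\Phi$ be non-degenerate. As in Theorem \ref{thm-local}, $[\Lambda(\Phi,b)]$ vanishes near $\mathfrak p$. Take $w$ and $h$ from Proposition \ref{prop-EL}, and put $\tilde e=(e,w)$. The closed form
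\[
\la\Phi e,du\ra+\tfrac12\,d\la h\tilde e,\tilde e\ra
\]
equals $\la\Phi'\tilde e,d(u,w)\ra$, where $\Phi'=\Phi+\ell^*h$ on shell. The same proposition shows that it defines the required ideal.

Conversely, write $\varepsilon=\Phi'\tilde e$ and $\tilde e=t\varepsilon$, and put $b'=1-t\Phi'$. The isotropic module $\Lambda'=\Lambda(\Phi',b')$ maps onto $(Y\oplus R^k)^*$. So it is a graph, and a free lagrangian.

Set $w=0$. Let $\Phi$ be the block of $\Phi'$ with rows $u$ and columns $e$, and let $b$ consist of the columns $e$ of $b'$. Then $\Phi$ is a multiplier and $be=0$. Linearizing $b'\tilde e=0$ shows that the other columns of $b'$ vanish on shell. Hence $\Lambda(\Phi,b)$ is the image in $H(Y)$ of the kernel of the projection $\Lambda'\to R^k$. This projection is onto. So $\Lambda(\Phi,b)$ is a transverse symplectic reduction of $\Lambda'$, and it is a lagrangian.
\end{proof}

On a regular system, a conserved presymplectic current locally gives a multiplier \cite{Kh}. Definition \ref{def-multiplier} is thus a non-degeneracy condition of the kind sought there. For $\dot u=f(u)$ and a multiplier of order zero, it holds as soon as the matrix $\Phi$ is invertible, which is Henneaux's condition.

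\subsection{Shifted moment maps}

Consider a symplectic gauge system with ghosts in degree $1$ only, and a local BV model for it. In this model $\delta x_1^*=bx_0^*$, where $b$ lifts $a_0^*$ and kills the Euler--Lagrange expressions. By Noether's second theorem, $b^*$ defines gauge symmetries of $\alpha$. They are defined off shell, and they extend the given symmetries $a_0$ of the equations.

The algebra $A_0'$ is the derived zero locus of $bx_0^*$ in $Z(\alpha)$. This function of degree $-1$ has the shape of the shifted moment map of \cite[Theorem A]{AC}. Theorem \ref{thm:A} is in this sense a local converse to that result, valid in field theory. The difference is that our symmetries need only close under brackets on shell.

\subsection{A regular symplectic system with no global action}

Take space-time $S^1\times\RR^2$, with angle $\vartheta$ on $S^1$, and put $\Delta=\pa_1^2+\pa_2^2$ on $\RR^2$. The field $u$ takes values in the quaternions $\RR^4$. The operator $J=\mathbf i\pa_1+\mathbf j\pa_2$ is self-adjoint, and $J^2=-\Delta$.

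Choose smooth functions $\beta,\gamma$ of $\vartheta$ with disjoint supports, such that $\beta\neq0$ at $\pm\pi/2$ and $\gamma\neq0$ at $0$ and $\pi$. Put
\[
\ell=\cos\vartheta\,(1-\Delta)+\beta\,\pa_1\pa_2,\qquad\Phi=\sin\vartheta+\gamma J,\qquad Qy=\ell u,\qquad\omega=d\la\Phi y,du\ra .
\]
The system consists of four copies of a scalar equation of second order, whose principal symbol is a non-zero polynomial at every point. It is therefore regular and formally integrable.

The operators $\ell$ and $\Phi$ are self-adjoint and commute, so $Q\omega=0$. They satisfy
\[
(\sin\vartheta-\gamma J)\,\Phi+\frac{\gamma^2}{\cos\vartheta}\,\ell=\sin^2\vartheta+\gamma^2,
\]
where all the operators commute and the right hand side is invertible. Hence $\omega$ is symplectic.

Let $\Sigma$ be the circle of jets of the zero solution over $S^1\times\{0\}$. The lagrangian $\Lambda$ is defined over $C^\infty(S^1)[\pa_1,\pa_2]$. By Theorem \ref{thm-L} for this ring, its class does not change when we set $\pa_1=\pa_2=0$. This gives the loop $\{(\cos\vartheta\,\xi,\ \sin\vartheta\,\xi):\xi\in\RR^4\}$, which comes from a loop in $U(4)$ whose determinant has degree $\pm4$. So $m(\omega)\neq0$.

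By Theorem \ref{thm-global}, $(A,Q,\omega)$ has a BV model near every closed arc of $\Sigma$. It has none near $\Sigma$, whatever auxiliary fields and derivatives one allows.

\begin{thebibliography}{CDH4}
\small
\bibitem[AC]{AC} M.~Anel, D.~Calaque, \emph{Shifted symplectic reduction of derived critical loci}, Adv. Theor. Math. Phys. 26 (2022), 1543--1583.
\bibitem[BDK]{BDK} A.~Barakat, A.~De Sole, V.~Kac, \emph{Poisson vertex algebras in the theory of Hamiltonian equations}, Jpn. J. Math. 4 (2009).
\bibitem[BBH]{BBH} G.~Barnich, F.~Brandt, M.~Henneaux, \emph{Local BRST cohomology in gauge theories}, Phys. Rep. 338 (2000).
\bibitem[BBBJ]{BBBJ} O.~Ben-Bassat, C.~Brav, V.~Bussi, D.~Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015).
\bibitem[BG]{BG} E.~Bouaziz, I.~Grojnowski, \emph{A $d$-shifted Darboux theorem}, arXiv:1309.2197.
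\bibitem[BBJ]{BBJ} C.~Brav, V.~Bussi, D.~Joyce, \emph{A Darboux theorem for derived schemes with shifted symplectic structure}, J. Amer. Math. Soc. 32 (2019).
\bibitem[BHL]{BHL} T.~Bridges, P.~Hydon, J.~Lawson, \emph{Multisymplectic structures and the variational bicomplex}, Math. Proc. Cambridge Philos. Soc. 148 (2010).
\bibitem[CDH1]{CDH1} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, W.~Steimle, \emph{Hermitian K-theory for stable $\infty$-categories I: Foundations}, Selecta Math. 29 (2023).
\bibitem[CDH2]{CDH2} Same authors, \emph{II: Cobordism categories and additivity}, arXiv:2009.07224.
\bibitem[CDH4]{CDH4} Same authors, \emph{IV: Karoubi--Grothendieck--Witt theory}, arXiv:2611.13248.
\bibitem[Co]{Co} A.~Connes, \emph{An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\RR$}, Adv. Math. 39 (1981).
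\bibitem[Cu]{Cu} J.~Cuntz, \emph{Bivariant K-theory and the Weyl algebra}, K-Theory 35 (2005).
\bibitem[DGG]{DGG} I.~Dneprov, M.~Grigoriev, V.~Gritzaenko, \emph{Presymplectic minimal models of local gauge theories}, J. Phys. A 57 (2024).
\bibitem[DGM]{DGM} I.~Dneprov, M.~Grigoriev, M.~Markov, \emph{Asymptotic boundary structure of Lagrangian gauge theories}, arXiv:2606.29587.
\bibitem[Dr]{Dr} K.~Druzhkov, \emph{Lagrangian formalism and the intrinsic geometry of PDEs}, arXiv:2211.15179.
\bibitem[FK]{FK} G.~Felder, D.~Kazhdan, \emph{The classical master equation}, Contemp. Math. 610 (2014).
\bibitem[Gi]{Gi} E.~Giroux, \emph{Formes g\'en\'eratrices d'immersions lagrangiennes dans un espace cotangent}, Lecture Notes in Math. 1416 (1990).
\bibitem[Gr]{Gr} M.~Grigoriev, \emph{Presymplectic gauge PDEs and Lagrangian BV formalism beyond jet-bundles}, arXiv:2212.11350.
\bibitem[He]{He} M.~Henneaux, \emph{Equations of motion, commutation relations and ambiguities in the Lagrangian formalism}, Ann. Physics 140 (1982).
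\bibitem[Ka1]{Ka1} M.~Karoubi, \emph{Localisation de formes quadratiques II}, Ann. Sci. \'Ecole Norm. Sup. 8 (1975).
\bibitem[Ka2]{Ka2} M.~Karoubi, \emph{Stabilization of the Witt group}, arXiv:math/0509617.
\bibitem[Kh]{Kh} I.~Khavkine, \emph{Presymplectic current and the inverse problem of the calculus of variations}, J. Math. Phys. 54 (2013).
\bibitem[KSY]{KSY} J.~Kryczka, A.~Sheshmani, S.-T.~Yau, \emph{Derived moduli spaces of nonlinear PDEs II: variational tricomplex and BV formalism}, arXiv:2406.16825.
\bibitem[La]{La} F.~Latour, \emph{Transversales lagrangiennes, p\'eriodicit\'e de Bott et formes g\'en\'eratrices pour une immersion lagrangienne dans un cotangent}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).
\bibitem[Lu]{Lu} J.~Lurie, \emph{Higher Algebra}, 2017.
\bibitem[NR]{NR} A.~Neeman, A.~Ranicki, \emph{Noncommutative localisation in algebraic K-theory I}, Geom. Topol. 8 (2004).
\bibitem[PTVV]{PTVV} T.~Pantev, B.~To\"en, M.~Vaqui\'e, G.~Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).
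\bibitem[Pa]{Pa} F.~Paugam, \emph{Towards the mathematics of quantum field theory}, Springer, 2014.
\bibitem[Qu]{Qu} D.~Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. 341 (1973).
\bibitem[Ra1]{Ra1} A.~Ranicki, \emph{The algebraic theory of surgery I}, Proc. London Math. Soc. 40 (1980).
\bibitem[Ra2]{Ra2} A.~Ranicki, \emph{Algebraic and geometric surgery}, Oxford Univ. Press, 2002.
\bibitem[Ri]{Ri} J.~F.~Ritt, \emph{Differential algebra}, Amer. Math. Soc., 1950.
\bibitem[Sch]{Sch} M.~Schlichting, \emph{Hermitian K-theory, derived equivalences and Karoubi's fundamental theorem}, J. Pure Appl. Algebra 221 (2017).
\bibitem[Ta]{Ta} F.~Takens, \emph{A global version of the inverse problem of the calculus of variations}, J. Differential Geom. 14 (1979).
\bibitem[Wa]{Wa} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.
\bibitem[We]{We} C.~Weibel, \emph{Mayer--Vietoris sequences and module structures on $NK_*$}, Lecture Notes in Math. 854 (1981).
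\end{thebibliography}

\end{document}
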